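\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\BG}{\mathbb G}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CP}{\mathcal P}
\newcommand{\pd}{\operatorname{projdim}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
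\newcommand{\hh}{\operatorname{H}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\md}{\mathrm{mid}}
\newcommand{\so}{\mathrm{soc}}
\newcommand{\syz}[3]{\Omega^{#2}_{#1}(#3)}
\newcommand{\hspoly}[4]{{\tau}_{#1}^{#2}(#3;#4)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}
\renewcommand{\theitheorem}{\Roman{itheorem}}

\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}

\theoremstyle{remark}
\newtheorem*{Question}{Question}

\numberwithin{equation}{theorem}

\begin{document}
\title[Oscillating Hilbert-Samuel functions]
{Higher Hilbert-Samuel functions of oscillating degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 13D40; Secondary 13D02, 13D07}


\begin{abstract}
Let $M$ be a finitely generated module of infinite projective dimension over a local ring
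$(R,\fm)$. We show that, for large $i$, the degree of the polynomial giving the length of
$\Tor^R_i(M,R/\fm^{n+1})$ takes at most one value other than $\dim R-1$, and that any value
allowed by the bounds of Iyengar and Puthenpurakal can occur for infinitely many $i$. In
particular, dimensions of syzygies need not stabilize. The construction also produces
periodic modules with non-constant Betti numbers over Artinian local rings, so Betti
sequences need not be eventually non-decreasing.
\end{abstract}

\maketitle

\section*{Introduction}
Let $(R,\fm)$ be a commutative Noetherian local ring and $M$ a finite (that is, finitely
generated) $R$-module. By a result of Kodiyalam \cite{Ko}, for each $i\ge1$ the function
\[
n\mapsto \ell_R\,\Tor^R_i(M,R/\fm^{n+1})
\]
agrees for large $n$ with a polynomial $\hspoly iRMz$. The zero polynomial is assigned degree
$-1$. The main theorem of Iyengar and Puthenpurakal \cite{IP} asserts that
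\[
\depth R-1\le \deg\hspoly iRMz\le \dim R-1
\]
whenever $\depth R\ge1$ and $\pd_RM\ge i$.

Crabbe, Katz, Striuli, and Theodorescu \cite{CKST} later identified the degree as
$\dim\syz iRM-1$, where $\syz iRM$ is the $i$th syzygy of $M$; see \eqref{formula}. This
leaves the problem of finding that dimension. Of two consecutive syzygies of a module of
infinite projective dimension, at least one has dimension $\dim R$. It is thus natural to ask
whether, for such a module, the upper bound is attained for all $i\gg0$; equivalently, whether
the dimensions of its syzygies stabilize. This question is explored in \cite[\S5]{CKST},
recorded in \cite[Question 3]{BL}, and attributed to Iyengar in \cite{DHN}. The answer is
positive when all associated primes of $R$ have maximal dimension. Beck and Leamer \cite{BL}
proved that it is also positive when $R$ is equidimensional and the Betti numbers of $M$ are
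eventually non-decreasing. Further cases are treated in \cite{As,DHN}.

We prove that the answer is negative, and that the degree can return infinitely often to any
value within the bounds of \cite{IP}. From now on $k$ is a field of characteristic zero. A set
$\Sigma\subseteq\BZ$ is \emph{periodic} if $\Sigma+q=\Sigma$ for some $q>0$.

\begin{itheorem}
\label{imain}
Let $0\le g\le h<d$ be integers, and let $\Sigma$ be a non-empty periodic set of even
integers, any two of which differ by at least $d-h+2$. There exist a local ring $R$,
essentially of finite type over $k$, with $\depth R=g$ and $\dim R=d$, and a non-zero finite
$R$-module $M$ with a periodic minimal free resolution, such that for each $i\ge1$
\[
\deg\hspoly iRMz=
\begin{cases}
h-1&\text{if } i\in\Sigma\\
d-1&\text{if } i\notin\Sigma
\end{cases}
\]
\end{itheorem}

The next result holds over every local ring. It shows that there is no room for a third value,
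and that the spacing condition above is necessary when $d-h$ is even. Its last part removes
equidimensionality from the result of Beck and Leamer.

\begin{itheorem}
\label{itwo}
Let $R$ be a local ring of dimension $d\ge1$ and $M$ a finite $R$-module with
$\pd_RM=\infty$. Suppose that the set
\[
\Sigma(M)=\{i\ge d\mid \deg\hspoly iRMz<d-1\}
\]
is not empty. There is then an integer $h$ with $\depth R\le h<d$ such that:
\begin{enumerate}[\quad\rm(1)]
\item $\deg\hspoly iRMz=h-1$ for every $i\in\Sigma(M)$;
\item distinct elements of $\Sigma(M)$ differ by at least $d-h+1$;
\item $\Sigma(M)$ is finite if the Betti numbers of $M$ are eventually non-decreasing.
\end{enumerate}
\end{itheorem}

Together the two theorems determine the possible asymptotic degrees.

\begin{icorollary}
\label{ivalues}
Over a local ring of depth $g$ and dimension $d\ge1$, the set of values that
$\deg\hspoly iRMz$ takes infinitely often, for a finite module $M$ of infinite projective
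dimension, is $\{h-1,d-1\}$ for some $h$ with $g\le h\le d$. Every such triple $(g,h,d)$ occurs.
\end{icorollary}

De Stefani, Huneke, and N\'u\~nez-Betancourt \cite[Question 1.2]{DHN} asked whether, over a
ring of dimension $d\ge 1$, a module of finite length and infinite projective dimension must have
$i$th syzygy of infinite length for all $i>d+1$. Theorem \ref{finite length}, which is the
case $h=0$ of Theorem \ref{imain}, gives for each $d$ a module for which this fails infinitely
often. In a related direction, Liu and Lyle \cite{LL} recently found rings of dimension one
whose residue field is an infinite syzygy. Over those rings, syzygies of finite length occur
arbitrarily late as the module varies.

By Theorem \ref{itwo}(3), the modules in Theorem \ref{imain} answer in the negative a question
of Avramov \cite{Av}, stated as a conjecture in \cite{BL,DHN}: is every Betti sequence over a
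local ring eventually non-decreasing? In fact, this fails already over Artinian rings.

\begin{itheorem}
\label{ibetti}
Fix $q\ge3$. For each $a\gg0$ there exist an integer $N\ge1$, an Artinian local $k$-algebra
$R$, and a finite $R$-module $M$ with a periodic minimal free resolution, such that
\[
\beta^R_i(M)=
\begin{cases}
N(a+1)&\text{if } i\equiv0,1\pmod q\\
Na&\text{otherwise}
\end{cases}
\]
\end{itheorem}

Thus bounded Betti sequences need not be eventually constant, which answers a question of
Ramras \cite{Ra}. Periodic modules of arbitrary period were found by Gasharov and Peeva
\cite{GP}, but those have constant Betti numbers. For recent general bounds on ratios of
consecutive Betti numbers, see Kimura \cite{Ki}.

Our method is to prescribe the complex, and then to look for a ring over which it is exact. As
in Heitmann's counterexample to the rigidity of Tor \cite{He}, the starting point is a generic
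complex. In Section \ref{prelim} we show that a generic periodic complex of large rank is exact
in low degrees. Section \ref{growth} contains the proof of Theorem \ref{itwo}. In Section
\ref{artinian} the generic ring is truncated, and the resulting homology is cancelled against
that of modules whose Betti tables have two rows; this yields Theorem \ref{ibetti}. Section
\ref{positive} attaches a component of positive dimension on which prescribed differentials
vanish, and completes the proof of Theorem \ref{imain}.

\section{Preliminaries}
\label{prelim}
Fix an even integer $p\ge4$. Complexes are graded homologically, and $C[l]_i=C_{i-l}$.

\begin{chunk}
\label{cyclic}
A \emph{cyclic complex} is a $\BZ/p$-graded module with a square-zero endomorphism of degree
$-1$. It can be unrolled to an ordinary complex of period $p$. A bounded complex is viewed as
a cyclic one by reducing degrees modulo $p$. As $p$ is even, tensor products and Hom complexes
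are defined with the usual signs.

If $F$ is a cyclic complex of free modules, then $F\otimes-$ preserves short exact sequences of
bounded complexes. It also preserves quasi-isomorphisms between them, because a bounded exact
complex has a finite filtration with contractible quotients.

For a finite-dimensional $\BZ/p$-graded vector space $U$, set
\[
[U]=\sum_i(\dim_kU_i)\,t^i\in\BQ[t]/(t^p-1)
\]
The \emph{rank vector} of a cyclic complex of finite free modules is defined likewise. Let
$\CH\subset\BQ[t]/(t^p-1)$ be the ideal of elements vanishing at $t=-1$. Multiplication by
$1+t$ is bijective on $\CH$. The element $\sigma=1+t+\dots+t^{p-1}$ lies in $\CH$, and
$(1+t)\sigma=2\sigma$.
\end{chunk}

\begin{chunk}
\label{pure}
For any integers $d_0<\dots<d_n$ there is a non-zero graded module of finite length over
$k[x_1,\dots,x_n]$ whose minimal resolution is \emph{pure of type} $(d_0,\dots,d_n)$; that is,
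its $i$th term is generated in degree $d_i$. This is proved in \cite{EFW} and \cite{ES}. By
the equations of Herzog and K\"uhl \cite{HK}, the Betti numbers $\beta_i$ of such a module are
proportional to
\[
\prod_{l\ne i}|d_l-d_i|^{-1}
\]
We shall let some of the differences $d_{i+1}-d_i$ tend to infinity, a device taken from
Berkesch, Erman, Kummini, and Sam \cite{BEKS}.
\end{chunk}

\begin{chunk}
\label{generic}
Let $V$ be a finite-dimensional $\BZ/p$-graded vector space with a homogeneous basis. Let $\CP$ be
the ring of polynomial functions on the space of endomorphisms of $V$ of degree $-1$, and
$Z=(z_{ab})$ the generic such endomorphism. Let $\CI$ be the ideal generated by the entries of
$Z^2$, and set
\[
A=\CP/\CI,\qquad \fa=(z_{ab})A,\qquad F=(V\otimes_kA,\,Z)
\]
We call $F$ the \emph{generic complex} on $V$. Every cyclic complex of free modules of rank
vector $[V]$ over a commutative $k$-algebra is obtained from $F$ by base change.

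The ring $A=\bigoplus_wA_w$ is standard graded, and we refer to this grading as the
\emph{weight}. The differentials of $F$ and of $\End_A(F)$ raise weight by one.
\end{chunk}

The proof of the next lemma uses invariant theory in a stable range, in the manner of the
Loday-Quillen-Tsygan theorem; see \cite{LQ}.

\begin{lemma}
\label{stable}
Suppose $\dim_kV_i\ge2s+3$ for all $i$. In weights at most $s$, one then has $\hh_i(F)=0$ for
all $i$, and $\hh_i(\End_A(F))=0$ for $i\not\equiv0,-1\pmod p$.
\end{lemma}

\begin{proof}
The linearly reductive group $\BG=\prod_i\mathrm{GL}(V_i)$ acts on $\CP$, $A$, and $F$. Consider
a \emph{tensor space}
\[
U=V_{i_1}\otimes\dots\otimes V_{i_a}\otimes V_{j_1}^*\otimes\dots\otimes V_{j_b}^*
\]
The action of the scalars shows that $(U\otimes\CP)^\BG=0$ unless $a=b$. When $a=b$, choose a
permutation $\pi$ and integers $m_l\ge0$ with $m_l\equiv j_l-i_{\pi(l)}\pmod p$. Form the
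tensor product of the elements
\[
Z^{m_l}|_{V_{j_l}}\in V_{i_{\pi(l)}}\otimes V_{j_l}^*\otimes\CP\qquad(1\le l\le a)
\]
and multiply it by a possibly empty product of traces $\tr(Z^{pm}|_{V_0})$ with $m\ge1$. Call
the resulting invariant a \emph{diagram}.

The diagrams of weight $w$ span $(U\otimes\CP_w)^\BG$, and they are linearly independent if
$\dim_kV_i\ge a+w$ for all $i$. Indeed, by the fundamental theorems of invariant theory
\cite{We}, the invariants of a tensor space are spanned by the complete pairings of its factors
$V_i$ with its factors $V_i^*$. These are independent when each $V_i$ occurs at most $\dim_kV_i$
times. Now $U\otimes\CP_w$ is the space of coinvariants of the symmetric group on
$U\otimes(\bigoplus_iV_i\otimes V_{i-1}^*)^{\otimes w}$. That group permutes the pairings, and
its orbits correspond to the diagrams.

Say that a diagram is \emph{reduced} if it has no traces and all $m_l\le1$. The other diagrams
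lie in $U\otimes\CI$, and they span $(U\otimes\CI)^\BG$. For $\CI_w$ is the image of
$\bigoplus_iV_i\otimes V_{i-2}^*\otimes\CP_{w-2}$ under contraction with $Z^2$; taking
invariants is exact; and this contraction turns each diagram into one that is not reduced.
Hence the reduced diagrams of weight $w$ form a basis of $(U\otimes A_w)^\BG$ when
$\dim_kV_i\ge a+w$ for all $i$.

Let $H$ be one of the homology spaces in the statement, in a weight $w\le s$. It is a
subquotient of a sum of tensor spaces with $a,b\le s+1$. It thus suffices to prove that
$(U\otimes H)^\BG=0$ for each tensor space $U$ with $a,b\le s+1$. For such $U$, the complexes
$(U\otimes F)^\BG$ and $(U\otimes\End_A(F))^\BG$ have bases of reduced diagrams in weights at
most $s+1$.

In a reduced diagram for $U\otimes V$, the last factor is joined to a factor of $U$ by $Z^m$
with $m\in\{0,1\}$. The differential replaces $m$ by $m+1$. It therefore maps the diagrams
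with $m=0$ bijectively onto those with $m=1$, and kills the latter. This settles the case of $F$.

In a reduced diagram for $U\otimes V\otimes V^*$, the last two factors may be joined to each
other, by $Z^0$ or $Z^1$. Such diagrams span a subcomplex lying in homological degrees $0$ and
$-1$. In any other diagram the last two factors are joined to factors of $U$, by $Z^m$ and
$Z^{m'}$. Letting $(m,m')$ range over $\{0,1\}^2$, with the rest of the diagram fixed, gives
a copy of the tensor square of $k\xrightarrow{=}k$, which is exact. This settles the case of
$\End_A(F)$.
\end{proof}

The lemma is useful only for large ranks, so we adopt a convention.

\begin{chunk}
\label{enlarge}
Fix $v\in\CH$ with positive integer coefficients. For $N\ge1$ let $A^{(N)}$ and $F^{(N)}$ be
the ring and the complex of \eqref{generic} for $[V]=Nv$. A module, or a bounded complex, $C$
over $A^{(N)}$ is \emph{$F$-exact} if $F^{(N)}\otimes_{A^{(N)}}C$ is exact.

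The complex $(F^{(N)})^{\oplus b}$ defines a surjection $A^{(bN)}\to A^{(N)}$. Along it, $C$
becomes a complex over $A^{(bN)}$, and this does not affect $F$-exactness. We usually write $V$,
$A$, $\fa$, and $F$ without reference to $N$. The phrase \emph{after enlarging $N$} means that
$N$ is replaced by a multiple, and that modules and algebras already constructed are viewed over
the new ring in this way.
\end{chunk}

\section{Growth}
\label{growth}
Here $(R,\fm)$ is any local ring, $M$ is a finite $R$-module with minimal free resolution
$(P,\partial)$, and $\Omega_i=\syz iRM=\Coker\partial_{i+1}$. We first recall the degree formula of
\cite{CKST}, along with a proof.

\begin{chunk}
\label{formula}
If $i\ge1$ and $\Omega_i\ne0$, then $\deg\hspoly iRMz=\dim\Omega_i-1$.

Indeed, view $\Omega_i$ as a submodule of $\fm P_{i-1}$. Then
\[
\Tor^R_i(M,R/\fm^{n+1})\cong(\Omega_i\cap\fm^{n+1}P_{i-1})/\fm^{n+1}\Omega_i
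\]
The Artin-Rees lemma provides $a\ge0$ such that, for $n\ge a$, this module lies between
$\fm^n\Omega_i/\fm^{n+1}\Omega_i$ and $\fm^{n-a}\Omega_i/\fm^{n+1}\Omega_i$. The lengths of
both are eventually polynomials in $n$ of degree $\dim\Omega_i-1$.
\end{chunk}

\begin{proof}[Proof of Theorem \ref{itwo}]
By \eqref{formula}, the set $\Sigma(M)$ consists of the $i\ge d$ with $\dim\Omega_i<d$. Let
$\fp$ be any prime with $\dim R/\fp=d$, so that $(\Omega_i)_\fp=0$ for all $i\in\Sigma(M)$.

(1) Take $i,j\in\Sigma(M)$ and a prime $\fq\notin\Supp\Omega_i$. The projective dimension of
$M_\fq$ is finite, hence at most $d$. So $(\Omega_l)_\fq$ is free for $l\ge d$, say of rank
$r_l$. The equations $r_i=0$ and $r_l+r_{l+1}=\beta^R_l(M)$ show that these ranks do not depend
on $\fq$. Taking $\fq=\fp$ gives $r_j=0$. Thus $\Supp\Omega_j\subseteq\Supp\Omega_i$, and by
symmetry the supports are equal. Let $h$ be their dimension. The associated primes of
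$\Omega_i$ are associated to $R$, so $h\ge\depth R$ by \cite[(1.2.13)]{BH}.

(2) Let $i<j$ be in $\Sigma(M)$. The homology of $0\to P_{j-1}\to\dots\to P_i\to0$ is supported
on $\Supp\Omega_i$. Tensor this complex with the Koszul complex on a system of parameters for
$\Omega_i$. The result is a complex of finite free modules, of length $j-1-i+h$, whose homology
is non-zero and of finite length. The New Intersection Theorem \cite{Ro} yields $j-1-i+h\ge d$.

(3) Assume the Betti numbers are eventually non-decreasing. By \cite[Theorem 8(a)]{BL}, for
$l\gg0$ each minimal prime of $\Omega_l$ is a minimal prime of $R$. Suppose $i\in\Sigma(M)$ is
large. The map $(\partial_{i-1})_\fp$ is injective, the ring $R_\fp$ is Artinian, and
$\beta^R_{i-1}(M)\ge\beta^R_{i-2}(M)$. Hence $\partial_{i-1}$ is a square matrix, invertible at
$\fp$. This holds for each choice of $\fp$, so $\dim\Omega_{i-2}<d$. The support of
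$\Omega_{i-2}$ is defined by $\det\partial_{i-1}$, so it contains a prime $\fq\supsetneq\fp$ with
$\dim R/\fq=d-1$. This is a minimal prime of $\Omega_{i-2}$ but not of $R$, a contradiction.
\end{proof}

\section{Artinian rings}
\label{artinian}
The aim of this section is to construct $F$-exact Artinian $A$-algebras. They are assembled
from modules of the following kind.

\begin{chunk}
\label{block}
Let $W$ be a finite $A$-module killed by a power of $\fa$. A \emph{block} structure on $W$ is a
decomposition of vector spaces $W=W^\tp\oplus W^\md\oplus W^\so$ such that
\begin{enumerate}[\quad\rm(a)]
\item $\fa W\subseteq W^\md\oplus W^\so$ and $\fa W^\so=0$;
\item $\hh(F\otimes_AW)=H^\tp+H^\so$, where $H^\tp$ and $H^\so$ consist of the classes of the
cycles in $V\otimes_kW^\tp$ and in $V\otimes_kW^\so$, respectively.
\end{enumerate}
Boundaries lie in $V\otimes_k\fa W$. So the sum in (b) is direct, and $H^\tp$ can be identified
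with the space of cycles in $V\otimes_kW^\tp$. The \emph{defect} of the block is
\[
\delta(W)=[H^\tp]-t[H^\so]
\]
It is additive on direct sums. Its value at $t=-1$ is the Euler characteristic of
$F\otimes_AW$, which is zero because $[V]\in\CH$. Thus $\delta(W)\in\CH$.

We use the same terminology when $A$ is replaced by a polynomial ring, and $F$ by the Koszul
complex on its variables.
\end{chunk}

\begin{lemma}
\label{glue}
Let $W$ be a block with $\delta(W)=0$. There are $k$-linear maps $\gamma_{ab}\colon W\to W^\so$,
vanishing on $W^\md\oplus W^\so$, such that the operators $z_{ab}+\gamma_{ab}$ define an
$F$-exact $A$-module structure on $W$. The action of $\fa^2$ is unchanged.
\end{lemma}

\begin{proof}
By hypothesis, $\dim_kH^\tp_i=\dim_kH^\so_{i-1}$ for each $i$. Choose a linear map
$\gamma\colon V\otimes W^\tp\to V\otimes W^\so$ of degree $-1$ that induces a bijection
$H^\tp\to H^\so$ and vanishes on a graded complement of $H^\tp$. Let $\gamma_{ab}$ be its matrix
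entries, extended by zero to $W$.

By (\ref{block}.a), the product of any $\gamma_{ab}$ with a variable, or with another such map, is
zero in either order. So the product of two of the new operators equals the product of the
corresponding old ones. The new operators therefore commute and satisfy the quadratic relations
defining $A$.

For both module structures, $W'=W^\md\oplus W^\so$ is a submodule with the same action, and
the quotient is $W^\tp$ with trivial action. For the old structure the connecting map
\[
V\otimes W^\tp\longrightarrow\hh(F\otimes_AW')
\]
has kernel $H^\tp$ and cokernel $H^\so$. The new connecting map is obtained by adding to it the map
induced by $\gamma$, so it is bijective. This is the desired exactness.
\end{proof}

The next lemma is the key to the construction: defects of blocks point in every direction.

\begin{lemma}
\label{cone}
There exist an integer $\nu\ge1$ and finitely many blocks for the Koszul complex of
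$k[x_1,\dots,x_\nu]$ such that each element of $\CH$ is a non-negative rational combination of
their defects.
\end{lemma}

\begin{proof}
Let $\zeta$ range over the complex $p$th roots of unity other than $-1$. Let $u\in\CH$ be the
element with $u(\zeta)=(1+\zeta)^{-1}$ for all $\zeta$.

\smallskip

\emph{Claim}. The elements $-tu$ and $u^a$, for $a\ge2$, generate $\CH\otimes\BR$ as a convex cone.

If not, there is a non-zero real linear form $\lambda$ that is non-negative on all of them.
Write $\lambda(f)=\sum c_\zeta f(\zeta)$. The series $\sum_{a\ge2}\lambda(u^a)z^a$ represents a
rational function whose poles are the numbers $1+\zeta$ with $c_\zeta\ne0$. Its coefficients
are non-negative, so by Pringsheim's theorem one of its poles of least modulus is a positive
real number. That pole can only be $2$. Since $|1+\zeta|<2$ for $\zeta\ne1$, it follows that
$\lambda(f)=c_1f(1)$ with $c_1>0$. But then $\lambda(-tu)<0$. The claim is proved.

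\smallskip

A set generates $\CH\otimes\BR$ as a cone precisely when $0$ is interior to its convex hull.
Hence $-tu$ and $u^2,\dots,u^{a_0}$ suffice, for some $a_0$, and so do any sufficiently small
perturbations of these elements. Set $\nu=2a_0$ and multiply by $(1+t)^{\nu+1}$. We find that the
same holds for the elements
\[
-t(1+t)^\nu\qquad\text{and}\qquad(1+t)^j\quad\text{with}\quad\nu/2<j<\nu
\]
Defects are rational vectors, so it remains to approximate each of these elements by positive
multiples of defects.

The first is the defect of $k=k^\so$. For the others, take $L\ge1$ and a module $W$ of finite
length with a pure resolution of type
\[
(0,1,\dots,j,\,L+j+1,\dots,L+\nu)
\]
It is generated in degree $0$ and its socle lies in degree $L$. Its $i$th Koszul homology is
represented in $\bigwedge^ik^\nu\otimes W_0$ when $i\le j$, and in $\bigwedge^ik^\nu\otimes W_L$
when $i>j$. Thus $W$ is a block, with $W^\tp=W_0$ and $W^\so=W_L$, and
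\[
\delta(W)=\sum_{i\le j}\beta_it^i-\sum_{i>j}\beta_it^{i+1}
\]
Normalize the Betti numbers as in \eqref{pure} and let $L\to\infty$. Then
$\beta_i\sim L^{j-\nu}/(i!\,(j-i)!)$ for $i\le j$, while $\beta_i=O(L^{-j-1})$ for $i>j$. As
$j+1>\nu-j$, suitable positive multiples of $\delta(W)$ converge to $(1+t)^j$.
\end{proof}

\begin{chunk}
\label{admissible}
Fix $\nu$ as in Lemma \ref{cone}. Call $v\in\CH$ \emph{admissible} if $v=(1+t)^\nu m$ for some
$m\in\BZ[t]/(t^p-1)$ with positive coefficients. If $v(t)$ is admissible, so is $v(t^{-1})$.

The inverse of multiplication by $(1+t)^\nu$ on $\CH$ is continuous and sends $\sigma$ to
$2^{-\nu}\sigma$. Consequently, every element of $\CH$ close enough to $\sigma$ has an admissible
positive integer multiple.
\end{chunk}

\begin{proposition}
\label{artin}
Let $v$ be admissible and $s\ge1$. For all $N\gg0$ there is an $F$-exact local $A$-algebra $R_0$,
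finite-dimensional over $k$, with a homomorphism of $A$-algebras $R_0\to A/\fa^s$.
\end{proposition}

\begin{proof}
Choose $L\ge p$ such that $(x_1,\dots,x_\nu)^L$ kills the blocks of Lemma \ref{cone}. We may
assume $s\ge L$. Let $N\ge2s+3$, and write $v=(1+t)^\nu m$ as in \eqref{admissible}.

Let $\Gamma$ be the set of those elements of $m\CH$ that are defects of blocks over $A$ killed
by $\fa^L$. It is closed under addition. The direct sum of the shifts of the Koszul complex, with
multiplicities the coefficients of $Nm$, has rank vector $Nv$. It defines a homomorphism
$A\to k[x_1,\dots,x_\nu]$, along which a block of defect $D$ for the Koszul complex becomes a
block over $A$ of defect $NmD$. So by Lemma \ref{cone}, for each $\delta\in\Gamma$ there is an
integer $b\ge1$ with $-b\delta\in\Gamma$. Then $-\delta=(b-1)\delta-b\delta$ is in $\Gamma$.
Thus $\Gamma$ is a group.

For $j\le s$ set $B_j=A/\fa^{j+1}$. By Lemma \ref{stable}, the homology of $F\otimes_AB_j$ is
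concentrated in weight $j$, and there are exact sequences
\[
0\to V_{i+j}\otimes A_0\to\dots\to V_{i+1}\otimes A_{j-1}\to V_i\otimes A_j
\to\hh_i(F\otimes_AB_j)\to0
\]
Hence $B_j$ is a block, with $B_j^\tp=0$ and $B_j^\so=A_j$, and
\[
\delta(B_j)=-tNv\,\theta_j\qquad\text{where}\qquad
\theta_j=\sum_{l=0}^j(\dim_kA_{j-l})(-t)^{-l}
\]
Since $A_0=k$, the elements $\theta_0,\dots,\theta_{p-1}$ generate $\BZ[t]/(t^p-1)$ as a group.
The blocks $B_0,\dots,B_{p-1}$ are killed by $\fa^L$, so $\Gamma$ contains $\BZ[t]\cdot Nv$. In
particular it contains $-\delta(B_s)$. Choose a block $W$ with $\fa^LW=0$ and
$\delta(B_s\oplus W)=0$. Let $R_0$ be the $F$-exact module that Lemma \ref{glue} produces from
$B_s\oplus W$.

It remains to make $R_0$ a ring. The maps $\gamma_{ab}$ vanish on $B_s$ and take values in
$A_s\oplus W^\so$. So $B_s$, with its original structure, and $U=A_s\oplus W$ are submodules of
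$R_0$. Their sum is $R_0$ and their intersection is $A_s$. Moreover $\fa^sU=0$, as $s\ge L$ and
the action of $\fa^2$ has not changed. Therefore $\{(b,-b)\mid b\in A_s\}$ is an ideal of the
trivial extension $B_s\ltimes U$. The quotient by this ideal is a local $A$-algebra, isomorphic to
$R_0$ as an $A$-module. Factoring out $U$ gives $A/\fa^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ibetti}]
Take $p=2q$. For $a\gg0$ the element $a\sigma+(1+t)(1+t^q)$ of $\CH$ has an admissible integer
multiple $v$, by \eqref{admissible}. Let $R$ be a ring given by Proposition \ref{artin}. The
ideal $\fa$ maps into its maximal ideal, so $F\otimes_AR$ unrolls to a minimal exact complex of
free $R$-modules. The cokernel $M$ of its first differential has the desired resolution.
\end{proof}

\section{Syzygies of finite length}
\label{positive}
Theorem \ref{imain} will follow from the result below by a flat base change.

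\begin{theorem}
\label{finite length}
Let $c\ge1$, and let $\Sigma$ be a non-empty periodic set of even integers, any two of which
differ by at least $c+2$. There exist a local ring $R$ of dimension $c$, essentially of finite
type over $k$ and with residue field $k$, and a non-zero finite $R$-module $M$ with a periodic
minimal free resolution, such that for each $i\ge0$ the module $\syz iRM$ has finite length if
$i\in\Sigma$, and has support $\operatorname{Spec}R$ otherwise.
\end{theorem}

Choose $q>0$ with $\Sigma+q=\Sigma$, and set
\[
n=c+1,\qquad p=4q,\qquad S=k[x_1,\dots,x_n]
\]
Note that $q$ is even and $q>n$. We begin with a complex over $S$ whose differentials vanish in
the right places.

\begin{lemma}
\label{model}
There is a cyclic complex $G$ over $S$ with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item $G$ is a finite direct sum of shifts of minimal resolutions of graded modules of finite
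length, and $G[q]\cong G$.
\item $\partial^G_i=0$ if and only if $i\in\Sigma$.
\item The rank vector $v$ of $G$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $i\notin\Sigma$ lies in an interval $\{a+1,\dots,a+n\}$ disjoint from $\Sigma$. Let $G^i$ be
a pure resolution as in \eqref{pure}, placed in degrees $a,\dots,a+n$, whose type has
$d_{i-a}-d_{i-a-1}=1$ and all other consecutive differences equal to $L$. Its non-zero
differentials are those indexed by the interval. Make these choices so that $G^{i+q}=G^i[q]$.

Let $L\to\infty$, and normalize ranks as in \eqref{pure}. The ranks of $G^i$ in degrees $i-1$ and
$i$ are of order $L^{1-n}$, with ratio tending to $1$, and the others are $O(L^{-n})$. So positive
multiples of the rank vector of $G^i$, which lies in $\CH$, converge to $t^{i-1}+t^i$.

No odd integer is in $\Sigma$, and the sum of $t^{i-1}+t^i$ over the odd classes modulo $p$ is
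$\sigma$. Hence $\sigma$ can be approximated arbitrarily well by rational combinations of the rank
vectors of all the $G^i$, with coefficients that are positive and depend only on $i$ modulo $q$.
Now apply \eqref{admissible}, clear denominators, and let $G$ be the corresponding direct sum.
\end{proof}

\begin{chunk}
\label{setup}
We use the conventions of \eqref{enlarge} for this $v$. Set $\Lambda=A\otimes_kS$, and let $\fn$
be its maximal ideal generated by $\fa$ and $x_1,\dots,x_n$. For $\Lambda$-modules, \emph{finite
length} will mean finite and killed by a power of $\fn$.

The complex $G^{\oplus N}$ defines a homomorphism $A\to S$, and hence a surjection
$\Lambda\to S$ that takes $\fn$ to $(x_1,\dots,x_n)$. These maps are compatible with enlarging
$N$. We view $S$-modules $Y$ as $\Lambda$-modules in this way, so that
$F\otimes_AY=(G\otimes_SY)^{\oplus N}$.

Fix $e\ge1$ such that the elements $y_l=x_l^e$ kill $\hh(G)$. A \emph{standard quotient} is a ring
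\[
T=S/(x_1^{e_1},\dots,x_j^{e_j})\qquad\text{with}\quad1\le j\le n
\quad\text{and}\quad e_1,\dots,e_j\ge e
\]
\end{chunk}

The plan is to alter a standard quotient at $\fn$ until it becomes $F$-exact. The first step is
to match its homology against that of modules of finite length.

\begin{lemma}
\label{match}
Let $T$ be a standard quotient. There exist
\begin{enumerate}[\quad\rm(1)]
\item a complex $Y$ of finite $S$-modules, lying in degrees $0,\dots,2q$, with $\hh_0(Y)=T$ and
with $\hh_l(Y)$ of finite length for $l>0$;
\item a complex $Y'$ of $S$-modules of finite length, with zero differential, lying in degrees
$2q,\dots,3q-1$;
\item a quasi-isomorphism of cyclic complexes $G\otimes_SY\to G\otimes_SY'$ of degree $-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be a bounded complex of finite free $S$-modules whose differentials have entries in
$(y_1,\dots,y_n)$, and set $b_P(t)=\sum_l(\rank P_l)t^l$. If $G'$ is one of the resolutions making
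up $G$, then $G'\otimes_SP$ is quasi-isomorphic to $\hh(G')\otimes_SP$, which has zero
differential. Quasi-isomorphic bounded free complexes are homotopy equivalent, so
\[
G\otimes_SP\simeq\bigoplus_lG[l]^{\oplus\rank P_l}
\]
Since $G[q]\cong G$, the homotopy type of $G\otimes_SP$ depends only on $b_P$ modulo $t^q-1$.

We apply this to resolutions of three modules. The Koszul resolution $K$ of $T$ has
$b_K=(1+t)^j$. The Koszul resolution $P'$ of $Q'=S/(y_1^2,\dots,y_n^2)$ has $b_{P'}=(1+t)^n$. The
third module is the cokernel $Q''$ of the injection $S/(y_1,\dots,y_n)\to Q'$ given by
multiplication by $y_1\cdots y_n$. This injection lifts to the Koszul complexes: the basis element
indexed by a subset $J$ is multiplied by $\prod_{l\notin J}y_l$. The lifting is bijective in degree
$n$, and has entries in $(y_1,\dots,y_n)$ in the other degrees. Omitting from its mapping cone the
two terms that come from degree $n$ leaves a resolution $P''$ of $Q''$ of the required kind, with
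\[
b_{P''}=(1+t)^{n+1}-t^n(1+t)
\]
As $j\ge1$, we obtain an identity of polynomials
\[
t^nb_K+(1+t)^{j-1}b_{P''}=(1+t)^jb_{P'}
\]
Since $t$ is invertible modulo $t^q-1$, there are non-negative integers $f_l$ and $f'_l$ with
\[
b_K+\sum_{l=1}^qf_l\,t^l\,b_{P''}\equiv\sum_{l=2q+1}^{3q}f'_l\,t^l\,b_{P'}\pmod{t^q-1}
\]
Set $Y=K\oplus\bigoplus_lP''[l]^{\oplus f_l}$ and $Y'=\bigoplus_lQ'[l-1]^{\oplus f'_l}$. Then
$G\otimes_SY$ is homotopy equivalent to $G\otimes_S\bigoplus_lP'[l]^{\oplus f'_l}$, and the latter
maps quasi-isomorphically to $G\otimes_SY'[1]$.
\end{proof}

The map in (3) need not come from a map $Y\to Y'$. Over the generic ring, however, it does come
from an extension.

\begin{lemma}
\label{realize}
Let $T$ be a standard quotient. After enlarging $N$, there is a bounded $F$-exact complex $C$ of
$\Lambda$-modules such that $\hh_0(C)=T$, and $\hh_l(C)$ is zero for $l<0$ and has finite length
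for $l>0$.
\end{lemma}

\begin{proof}
Let $Y$ and $Y'$ be as in Lemma \ref{match}. Choose $s$ such that $(x_1,\dots,x_n)^s$ kills $Y'$;
then $\fa^sY'=0$ for every $N$. Enlarge $N$ so that Lemma \ref{stable} applies in weights at most
$s+p$.

Let $P\to Y$ be a resolution by finite free $\Lambda$-modules in non-negative degrees, truncated
by putting a cokernel in degree $p$. Let $Y'\to I$ be the minimal injective resolution over
$\Lambda$, truncated by putting a kernel in degree $-1$. Both maps are quasi-isomorphisms of
bounded complexes. Lemma \ref{match} thus gives a $\Lambda$-linear quasi-isomorphism of degree $-1$:
\[
\varphi\colon F\otimes_AP\to F\otimes_AY\to F\otimes_AY'\to F\otimes_AI
\]
Set $\CE=\End_A(F)$ and $\CD=\Hom_\Lambda(P,I)$; the latter is $\BZ$-graded. Then $\varphi$ is a cycle in
$\CE\otimes_A\CD$, with components $\varphi_l\in\CE_{-1-l}\otimes_A\CD_l$. The factorization above
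shows that $\fa^s\varphi=0$, and that $\varphi_l=0$ unless $0\le l\le3q-1$. Note that $3q-1\le p-3$.

\smallskip

\emph{Claim}. The cycle $\varphi$ is homologous to a cycle $\gamma\in\CE_{-1}\otimes_A\CD_0$.

Indeed, $I$ vanishes in degrees $\ge3q$, so for $l\ge0$ the module $\CD_l$ involves neither of the
truncated terms. It is thus a direct sum of copies of the injective hull of $\Lambda/\fn$. As an
$A$-module it is a direct sum of copies of the graded dual $A^\vee=\bigoplus_wA_w^*$.

The complex $\CE\cong F\otimes_AF^*$ is self-dual, so $\CE\otimes_AA^\vee$ is the graded $k$-dual
of $\CE$. The elements of $A^\vee$ killed by $\fa^r$ are those of $\bigoplus_{w<r}A_w^*$. For
$1\le l\le p-3$, Lemma \ref{stable} gives $\hh_{l+1}(\CE)=0$ in weights at most $s+p$. Dualizing,
we obtain for $r\le s+p$: each $\partial^\CE$-cycle in $\CE_{-1-l}\otimes_A\CD_l$ that is killed by
$\fa^r$ equals $\partial^\CE\eta$ for some $\eta\in\CE_{-l}\otimes_A\CD_l$ killed by $\fa^{r+1}$.

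Let $l$ be the largest index with $\varphi_l\ne0$, and suppose $l\ge1$. Since $\varphi$ is a cycle,
$\partial^\CE\varphi_l=0$. Choose $\eta$ for $\varphi_l$ as above, and subtract its total boundary
from $\varphi$. The new cycle has components only in the range $0,\dots,l-1$, and the power of
$\fa$ needed to kill it has gone up by at most one. After fewer than $p$ such steps we arrive at
$\gamma$.

\smallskip

Let $\gamma_{ab}\in\CD_0$ be the matrix entries of $\gamma$. That $\gamma$ is a cycle means that
each $\gamma_{ab}\colon P\to I$ is a chain map, and that $Z\gamma+\gamma Z=0$. On the complex of
$S$-modules $C=P\oplus I$, let $z_{ab}$ act by
\[
(\xi,\xi')\mapsto(z_{ab}\xi,\ z_{ab}\xi'+\gamma_{ab}\xi)
\]
These operators are $S$-linear chain maps. They commute because the $\gamma_{ab}$ are
$\Lambda$-linear, and they satisfy the relations of $A$ because $Z\gamma+\gamma Z=0$. Thus $C$ is
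a complex of $\Lambda$-modules, and there is an exact sequence $0\to I\to C\to P\to0$. This gives
the assertions about $\hh(C)$. Finally, up to a shift, $F\otimes_AC$ is the mapping cone of
$\gamma$. It is exact, since $\gamma$ is homotopic to the quasi-isomorphism $\varphi$.
\end{proof}

Next we pass from a complex to a module, using the results of Section \ref{artinian}.

\begin{lemma}
\label{embed}
After enlarging $N$, any given $\Lambda$-module of finite length embeds in an $F$-exact
$\Lambda$-module of finite length.
\end{lemma}

\begin{proof}
Suppose the module $U$ is killed by $\fn^s$. Transposition identifies $A$ and $F^*=\Hom_A(F,A)$ with
the generic ring and complex for the rank vector $Nv(t^{-1})$, and $v(t^{-1})$ is admissible. After
enlarging $N$, Proposition \ref{artin} gives a finite-dimensional local $A$-algebra $R_0$, mapping
onto $A/\fa^s$, with $F^*\otimes_AR_0$ exact. The module $\Hom_k(U,k)$ is a quotient of a finite
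direct sum $W$ of copies of $R_0\otimes_kS/(x_1,\dots,x_n)^s$. So $U$ embeds in $\Hom_k(W,k)$, and
$F\otimes_A\Hom_k(W,k)\cong\Hom_k(F^*\otimes_AW,k)$ is exact.
\end{proof}

\begin{lemma}
\label{module}
Let $T$ be a standard quotient. After enlarging $N$, there exist an $F$-exact $\Lambda$-module $X$
and a surjection $\pi\colon X\to T$ with kernel of finite length.
\end{lemma}

\begin{proof}
Let $C$ be as in Lemma \ref{realize}. Replacing it by a truncated free resolution, we may assume
that it consists of finite modules in non-negative degrees; see \eqref{cyclic}.

We may further assume that $C_l$ has finite length for all $l\ge1$. For if $l\ge1$ and $C_{l+1}$ has
finite length, so does the module of cycles in $C_l$. By the Artin-Rees lemma, $U=\fn^aC_l$ contains
no non-zero cycle when $a\gg0$. Dividing $C$ by the exact subcomplex $U\to\partial U$ makes the
length of $C_l$ finite, and one continues by descending induction.

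Let $l$ be the largest degree with $C_l\ne0$, and suppose $l\ge1$. By Lemma \ref{embed}, after
enlarging $N$ there is an embedding of $C_l$ in an $F$-exact module $W$ of finite length. The
complex
\[
0\to C_l\to C_{l-1}\oplus W\to C_{l-2}\to\cdots
\]
is an extension of $C$ by $W[l-1]$, so it is $F$-exact. Its first map is injective, and replacing
that map by its cokernel gives a shorter $F$-exact complex. The terms in positive degrees still have
finite length, and the term in degree zero still maps onto $T$ with kernel of finite length.
Repeating this step leads to a complex concentrated in degree zero, which is the module $X$.
\end{proof}

The last step is to pass from modules to rings.

\begin{proposition}
\label{ring}
Let $T$ be a standard quotient. Let $B$ be a quotient ring of $\Lambda$ such that $\Lambda\to T$
factors through a map $B\to T$ with kernel of finite length. After enlarging $N$, there is an
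$F$-exact module-finite $\Lambda$-algebra $R$ with $\Supp_\Lambda R=\Supp_\Lambda T$, and a
homomorphism of $\Lambda$-algebras $R\to B$.
\end{proposition}

\begin{proof}
We argue by induction on $\dim T=n-j$. If it is zero, then $\fn^sB=0$ for some $s$, and we take
$R=R_0\otimes_kS/(x_1,\dots,x_n)^s$ with $R_0$ as in Proposition \ref{artin}.

Suppose $j<n$, and let $\pi\colon X\to T$ be as in Lemma \ref{module}. Write $B=\Lambda/\fb$. Both
$\fb$ and $\Ann_\Lambda X$ contain $\fn^a\Ann_\Lambda T$ for $a\gg0$. We may therefore replace
$\fb$ by $\fb\cap\Ann_\Lambda X$, and assume that $X$ is a $B$-module.

Choose $a\ge e$ such that $u=x_{j+1}^a$ kills the kernels of $B\to T$ and of $\pi$. Multiplication
by $u$ on $B$ and on $X$ then induces $B$-linear maps
\[
\lambda\colon T\to B\qquad\text{and}\qquad\lambda'\colon T\to X
\]
They are injective, because $u$ is a non-zero divisor on $T$. Set $J=u^2B=\lambda(uT)$, and define
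$B$-linear maps
\[
\mu=\lambda\pi\colon X\to B\qquad\text{and}\qquad
\iota\colon J\to X,\quad\iota(\lambda(uf))=\lambda'(f)\ \text{ for } f\in T
\]
Then $\mu\iota$ is the inclusion of $J$ in $B$. For $\xi,\xi'\in X$ one has
\[
\mu(\xi)\xi'=\lambda'\big(\pi(\xi)\pi(\xi')\big)=\mu(\xi')\xi
\]
Hence the product $\xi\cdot\xi'=\mu(\xi)\xi'$ on $X$ is $B$-bilinear, commutative, and associative,
and $\mu$ is multiplicative.

The ring $T/u^2T$ is a standard quotient of smaller dimension, and $B/J$ maps onto it with kernel
of finite length. Let $R''\to B/J$ be given by the induction hypothesis, and set
$R'=R''\times_{B/J}B$. Then $J$ is an ideal of $R'$ with quotient $R''$, and $X$ is an $R'$-module
through $B$. Make $R'\oplus X$ a commutative $\Lambda$-algebra by
\[
(r,\xi)(r',\xi')=(rr',\ r\xi'+r'\xi+\mu(\xi)\xi')
\]
The $R'$-submodule $\{(b,-\iota b)\mid b\in J\}$ is an ideal, since
$(b,-\iota b)(0,\xi)=(0,b\xi-\mu(\iota b)\xi)=0$. Let $R$ be the quotient by it. The projection
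$R'\to B$ and $\mu$ together induce a homomorphism of $\Lambda$-algebras $R\to B$. There is an
exact sequence of $\Lambda$-modules
\[
0\to X\to R\to R''\to0
\]
It shows that $R$ is module-finite and $F$-exact, with the same support as $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite length}]
Apply Proposition \ref{ring} with $B=T=S/(x_1^e)$. Let $R$ be the localization of the resulting
algebra at the preimage of $(x_1,\dots,x_n)T$. Its residue field is $k$. The algebra maps onto
$T$ and is module-finite over $\Lambda$ with the same support as $T$, so $\dim R=n-1=c$.

The complex $F\otimes_AR$ is exact and minimal. Unroll it and set $M=\Coker\partial_1$. Then
$\syz iRM=\Coker\partial_{i+1}\ne0$ for all $i\ge0$.

Let $\fq$ be a non-maximal prime of $R$, with residue field $\kappa$. The condition on supports
shows that $\Lambda\to\kappa$ factors through $S$. By module-finiteness its kernel is not $\fn$,
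so some $x_l$ is non-zero in $\kappa$. The complex $G[x_l^{-1}]$ is split exact. Hence
$G\otimes_S\kappa$ is exact, and its differentials have the same ranks as those of $G$. It follows
that
\[
\dim_\kappa\big(\syz iRM\otimes_R\kappa\big)=N\rank\partial^G_i
\]
By Lemma \ref{model}(2) and Nakayama's lemma, $\syz iRM_\fq=0$ if and only if $i\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{imain}]
Let $R_1$ and $M_1$ be given by Theorem \ref{finite length} for $c=d-h$. Some free $R_1$-module has a
non-zero submodule of finite length, so $\depth R_1=0$. Let $Q$ be the localization of
$k[w_1,\dots,w_h]$ at the origin. As in \cite{IP}, the ring $R_2=Q\ltimes Q/(w_{g+1},\dots,w_h)$ has
depth $g$ and dimension $h$.

Let $R$ be the localization of $R_1\otimes_kR_2$ at the ideal generated by the maximal ideals of the
factors, and set $M=M_1\otimes_{R_1}R$. The map $R_1\to R$ is flat and local, with closed fiber
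$R_2$. So the minimal resolution of $M$ is obtained from that of $M_1$ by base change. By
\cite[(1.2.16) and (A.11)]{BH}, one has $\depth R=g$, $\dim R=d$, and
\[
\dim\syz iRM=\dim\syz i{R_1}{M_1}+h
\]
The right-hand side is $h$ for $i\in\Sigma$ and $d$ otherwise. Now apply \eqref{formula}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ivalues}]
The first assertion follows from parts (1) and (2) of Theorem \ref{itwo}. Theorem \ref{imain}
realizes each triple with $h<d$. For $h=d$, take $R=R_2[x]/(x^2)$ and $M=R/xR$, with $R_2$ as in
the preceding proof.
\end{proof}

When $d-h$ is even, Theorems \ref{imain} and \ref{itwo} describe all the periodic patterns of a
single parity that $\Sigma(M)$ can eventually follow. They do not decide the remaining patterns.

\begin{Question}
Can $\Sigma(M)$ contain infinitely many integers of each parity? Can it contain infinitely many
pairs at the least possible distance, $d-h+1$?
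\end{Question}

\end{document}
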